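# Fixed point localization in quantum K-theory for arbitrary torus actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Givental characterized the range of the permutation-equivariant K-theoretic J-function when the fixed points and one-dimensional orbits of a torus are isolated. We prove a characterization for every torus action on a smooth projective variety. The recursion relation is replaced by a membership condition in classical equivariant K-theory, which involves no moduli spaces of curves. This evaluates all edge integrals of virtual localization, in K-theory and in cohomology. As a consequence, if the fixed locus is finite, the algebra $K_T(X)$ and the class $[T_X]$ determine the K-theoretic J-function and the Gromov–Witten invariants of all genera.

## 1. Introduction

The theorem of [G2] characterizes the values of the J-function of $\mathbb P^N$ by two conditions on their restrictions to fixed points. At roots of unity, each restriction is a value of the J-function of a point. The other poles are simple, and their residues obey a recursion coming from covers of one-dimensional orbits. The argument applies to *GKM varieties*, those with finitely many fixed points and one-dimensional orbits.

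The best previous results known to us are the following.

* In K-theory, there are results for toric manifolds [G5], split toric fibrations [To] and Grassmannians [GY]. Yan [Y] treated the non-isolated orbits that arise in the study of flag varieties, by enlarging the torus and proving a vanishing theorem for broken orbits.
* In cohomology, Fan and Lee [FL], extending Brown [Br], gave a characterization for arbitrary actions. Its coefficients are virtual integrals over moduli of chains of orbits, which we call *edge integrals*. They are not evaluated there in general.
* Mustață and Mustață [MM] gave a procedure for computing cohomological edge integrals from the stacky GIT quotients of $X$ and of its Białynicki-Birula strata. Koto [Ko] obtained an explicit recursion for non-split toric bundles.
* For GKM varieties, the Gromov–Witten invariants are determined by the GKM graph [LS, HM].

Theorem A below removes all hypotheses on the action in K-theory, and eliminates the edge integrals from the characterization. Theorem B computes these integrals by triangular linear algebra from the classical K-ring. The cohomological versions of both theorems go beyond [FL] and [MM], since they require neither spaces of chains nor GIT quotients. Theorem C is the resulting rigidity statement.

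The vertex condition is the idea of Brown and Givental. The new condition is proved with an orbifold version, for fractional cocharacters, of the Seidel spaces used to define shift operators [Se, I]. It is motivated by Givental's loop space picture [G95]. In the cohomological GKM case, Milanov [Mi] has found a relation among the fixed point restrictions of the ratio of the J-function and the Gamma class, and has written the recursion as a fixed-point problem.

## 2. Statement of results

### Notation

Let $T$ be a complex torus with character lattice $\mathsf M$. Put $R=\mathbb Q[\mathsf M]$, with monomials $e^w$, and $\mathbb F=\operatorname{Frac}R$. We write $K$ and $G$ for the Grothendieck groups of algebraic vector bundles and coherent sheaves, tensored with $\mathbb Q$. Put $\wedge(V)=\sum_i(-1)^i\wedge^iV$.

Let $X$ be a connected smooth projective $T$-variety. The letters $F,F'$ denote connected components of $X^T$. Let $N_F^*=\bigoplus_w C_{F,w}$ be the weight decomposition of the equivariant conormal bundle. Put $\mathsf K=\bigoplus_FK(F)$. Restriction embeds $K_T(X)$ in $\mathsf K\otimes R$ and identifies $K_T(X)\otimes_R\mathbb F$ with $\mathsf K\otimes\mathbb F$ [Th, VV].

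**Series.** Degrees of curves lie in $\operatorname{Hom}(\operatorname{Pic}X,\mathbb Z)$. Fix a linearized very ample bundle $\mathcal A$ and put $|d|=d(\mathcal A)$.

Let $A=\bigoplus_{j\ge0}A_j$ be a commutative graded algebra with $A_0=\mathbb Q$. Assume it has ring endomorphisms $\Psi^r$ with $\Psi^1=\mathrm{id}$, $\Psi^r\Psi^s=\Psi^{rs}$ and $\Psi^rA_j\subset A_{rj}$. Symmetric functions give the theory of [G2]. Variables killed by all $\Psi^r$ with $r>1$ give ordinary quantum K-theory. Put $\Psi^re^w=e^{rw}$ and $\Psi^rQ^d=Q^{rd}$.

A *$V$-valued series* is a sum $\sum Q^dv_{d,j}$ with $v_{d,j}\in V\otimes A_j$, where $d=0$ or $|d|>0$. It must have finitely many terms of each *order* $|d|+j$. It is *small* if it has no term of order zero.

**Poles.** For $\alpha\in\mathsf M_{\mathbb Q}$, let $b\ge1$ be minimal with $b\alpha\in\mathsf M$, and put
$$u_\alpha=q^be^{b\alpha}.$$
A point $q\in\overline{\mathbb F}^{\times}$ has *slope* $\alpha$ if $u_\alpha$ is a root of unity there. A point has at most one slope.

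Let $\mathcal O_\alpha\subset\mathbb F(q)$ be the ring of functions with no pole of slope $\alpha$. Let $P_\alpha$ be the space of functions that vanish at $\infty$ and have only poles of slope $\alpha$. Then $\mathbb F(q)=\mathcal O_\alpha\oplus P_\alpha$. Write $\pi_\alpha$ for the projection to $P_\alpha$, and set
$$\mathcal K=\mathbb F[q^{\pm1}]\oplus\bigoplus_\alpha P_\alpha .$$

**J-functions.** For a small $\mathsf K\otimes\mathbb F[q^{\pm1}]$-valued series $t$, Givental's J-function is
$$J_X(t)=1-q+t+\sum_{n,d}Q^d\,\mathrm{ev}_{0*}\frac{\mathcal O^{\rm vir}\,t^{[n]}}{1-qL_0}.$$
The push-forward is from $[\overline M_{0,1+n}(X,d)/S_n]$, and unstable terms are omitted. The class $t^{[n]}$ is the $S_n$-equivariant product $\prod_{i=1}^n\mathrm{ev}_i^*t(L_i)$, recalled in §3.

For a small $K(F)\otimes\mathcal O_0$-valued series $\tau$, use stable maps to $F$ to define
$$\mathcal V_F(\tau)=\wedge(N_F^*)\sum_{n,d}Q^d\,\mathrm{ev}_{0*}\frac{\mathcal O^{\rm vir}\,\tau^{[n]}}{(1-qL_0)\,\wedge\big((R\pi_*\mathrm{ev}^*N_F)^*\big)} .$$
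Here $\pi$ is the universal curve and degrees are pushed forward to $X$. The *twisted J-function of $F$* is $1-q+\tau+\mathcal V_F(\tau)$. If $F$ is a point, it is $J_{pt}(\tau)$.

**Classical data.** For $\alpha\ne0$, let $X_\alpha$ be the fixed locus of the possibly disconnected group $\ker e^{b\alpha}\subset T$. It is smooth and projective. The torus acts on it through $e^{b\alpha}:T\to\mathbb G_m$, with fixed locus $X^T$. Let $u$ be the standard character of $\mathbb G_m$. Substituting $u\mapsto u_\alpha$, define
$$\mathcal G_\alpha=\operatorname{Image}\Big(K_{\mathbb G_m}(X_\alpha)\otimes_{\mathbb Q[u^{\pm1}]}\mathcal O_\alpha\longrightarrow\mathsf K\otimes\mathcal O_\alpha\Big).$$

For each $\alpha\neq0$, choose any rational cocharacter $k$ with $\langle\alpha,k\rangle=1$. Put
$$\Gamma_F^\alpha=\prod_w\frac{\prod_{0<r\le\langle w,k\rangle}\wedge(q^rC_{F,w})}{\prod_{\langle w,k\rangle<r\le0}\wedge(q^rC_{F,w})},\qquad r\in\mathbb Z.$$
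Write $\Gamma^\alpha$ for the diagonal operator with these entries. Define $\mu_F^\alpha\in\operatorname{Hom}(\operatorname{Pic}^TX,\mathbb Q)$ by $\mu_F^\alpha(\mathcal L)=\langle \mathrm{wt}(\mathcal L|_F),k\rangle$. We regard curve degrees as elements of the same space.

### The theorems

**Theorem A.** *Let $f=(f_F)$ be a $\mathsf K\otimes\mathcal K$-valued series with $f-(1-q)$ small. Then $f$ is a value of $J_X$ if and only if the following hold.*

* **(V)** *Each $f_F$ is a value of the twisted J-function of $F$. That is,*
$$\pi_0f_F=\mathcal V_F\big(f_F-\pi_0f_F-(1-q)\big).$$
* **(G)** *For each $\alpha\ne0$, every coefficient of the tuple of series $\big(Q^{\mu^\alpha_F}\,\Gamma^\alpha_F\,f_F\big)_F$ lies in $\mathcal G_\alpha$.*

*Every value of $J_X$ is a series of this kind. Conditions (V) and (G) compute $J_X(t)$ from $t$ by the iteration (7) below.*

For a fixed component $\mathcal Y$ of a moduli stack, put
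$$[\mathcal Y]^{\rm loc}=\mathcal O^{\rm vir}_{\mathcal Y}\big/\wedge\big((N^{\rm vir})^*\big).$$
A node of a fixed map is *balanced* if the cotangent weights of its two branches sum to zero.

For $\alpha\neq0$, let $\mathcal C_\alpha^{FF'}$ be the part of the fixed locus of $\coprod_d\overline M_{0,2}(X,d)$ where all nodes are balanced, $L_0$ has weight $\alpha$, and the markings $0,1$ map to $F,F'$. It parametrizes chains of covers of orbit closures. The edge integral is
$$I_\alpha^{FF'}(v)=\wedge(N_F^*)\,\mathrm{ev}_{0*}\frac{[\mathcal C_\alpha^{FF'}]^{\rm loc}\,\mathrm{ev}_1^*v(L_1)}{1-qL_0},\qquad v\in K(F')\otimes\mathcal O_\alpha .$$
Let $I_\alpha$ be the matrix with these entries.

**Theorem B.** *For $v\in\mathsf K\otimes\mathcal O_\alpha$, the vector $I_\alpha(v)$ is the unique $p\in\mathsf K\otimes P_\alpha$ such that $\Gamma^\alpha(v+p)\in\mathcal G_\alpha$.*

Both theorems also hold in equivariant cohomology, with the dictionary in §8.

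**Theorem C.** *Let $X,X'$ be connected smooth projective $T$-varieties. In parts 1 and 2, fix an isomorphism $X^T\cong X'^T$ covered by an isomorphism of equivariant normal bundles.*

1. *If it identifies $K_T(X)$ with $K_T(X')$, then $J_X(t)=J_{X'}(t)$ for all inputs $t$ independent of $Q$.*
2. *If it identifies $H_T^*(X)$ with $H^*_T(X')$, and $H^*_{\mathbb G_m}(X_\alpha)$ with $H^*_{\mathbb G_m}(X'_\alpha)$ for all $\alpha\neq0$, then the equivariant descendant Gromov–Witten invariants of $X$ and $X'$ agree in all genera.*
3. *If the fixed loci are finite, any $R$-algebra isomorphism $K_T(X)\to K_T(X')$ taking $[T_X]$ to $[T_{X'}]$ yields both conclusions.*

The identification of curve degrees is induced by the given data, as the proof shows.

## 3. Localization tools

### Denominators

**Lemma 1.** *Let a torus $S$ act on a separated Deligne–Mumford stack $Z$ of finite type. Suppose $\xi\in K_S(Z)$ has zero character on every geometric stabilizer of $[Z/S]$. Then $\xi$ acts nilpotently on $G_S(Z)$.*

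*Proof.* Filter $G_S(Z)$ by dimension of support. By dévissage, each graded piece is a quotient of a sum of Grothendieck groups of residual gerbes. With rational coefficients, each of these embeds in the representation ring of the geometric stabilizer. The stabilizer is reductive, so $\xi$ is zero in that ring. Thus $\xi$ lowers the filtration. ∎

In particular, suppose $p(\xi)$ has zero characters for a polynomial $p$ over the representation ring of $S$. Then $\xi$ acts invertibly once $p(0)$ is inverted. We use three cases.

**(a)** Suppose a subtorus $S'$ acts trivially on $Z$ after a finite cover, and with nonzero weights on an $S$-bundle $V$. Then $\wedge(V)$ acts invertibly once we invert $1-\chi$ for all characters $\chi$ nontrivial on $S'$.

Indeed, there are finitely many stabilizer types. The identity component of each is a torus isogenous to a subtorus of $S$ containing $S'$. So there are an integer $N$ and finitely many such characters $\chi_i$ such that each eigenvalue $\epsilon$ of a stabilizer element $g$ on $V$ satisfies $\epsilon^N=\chi_i(g)$ for some $i$. Take $p(x)=\prod\big(x-\prod_{j=1}^{\operatorname{rk}V}(1-\epsilon_j)\big)$, where each $\epsilon_j$ runs over all $N$-th roots of all the $\chi_i$.

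**(b)** If a line bundle $L$ has weight $\alpha$ on a $T$-fixed component, then $L^N-e^{N\alpha}$ acts nilpotently for some $N$. So $1/(1-qL)$ is a polynomial in $L$ with coefficients in $P_\alpha$. For the same reason, a line bundle of weight $-\alpha$ can be substituted for $q$ in any function in $\mathcal O_\alpha$.

**(c)** Suppose $s\in R[q]$ has no zero at a root of unity. Then $s^{[n]}$ acts invertibly over $\mathbb F$ on $[\overline M_{0,1+n}(F,d)/S_n]$. Indeed, its traces are given by finitely many products of nonzero elements $s_r(\epsilon)$. Here $\epsilon$ is a root of unity, and $s_r$ is obtained by applying $\Psi^r$ to the coefficients of $s$.

### Permutations

Regard $a\in G_T(Z)[q^{\pm1}]$ as a class on $Z\times B\mathbb G_m$. Tensor powers of complexes define the $S_n$-equivariant class $a^{\boxtimes n}$. These powers are compatible with products, pull-backs and, by the Künneth formula, proper push-forwards. They satisfy
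$$(a+a')^{\boxtimes n}=\sum_{i+j=n}\operatorname{Ind}_{S_i\times S_j}^{S_n}\big(a^{\boxtimes i}\boxtimes a'^{\boxtimes j}\big),\qquad (a^{\boxtimes m})^{\boxtimes n}=a^{\boxtimes mn}|_{S_m\wr S_n}.\tag{1}$$

For a scalar $\nu$, the power $\nu^{\boxtimes n}$ is the class function whose value on a permutation with cycle lengths $r_i$ is $\prod_i\Psi^{r_i}\nu$. Together with (1), this extends the powers to our series. The identities above persist, because they are polynomial identities in the $\Psi^r\nu$ that hold whenever the scalars are representations of general linear groups.

The class $t^{[n]}$ is the pull-back of $t^{\boxtimes n}$ by the maps $(\mathrm{ev}_i,L_i)$. For rational inputs we put $(a/s)^{[n]}=a^{[n]}/s^{[n]}$, using (c). Thus $\mathcal V_F$ is well defined, and by (b) it takes values in $K(F)\otimes P_0$.

### Virtual localization and cutting

We use two standard formulas. The first is virtual localization [GP, Qu, KS]: in localized equivariant $G$-theory,
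$$\mathcal O^{\rm vir}=\sum_{\mathcal Y}\iota_*[\mathcal Y]^{\rm loc}.$$
Here each fixed component carries the fixed part of the obstruction theory, and $N^{\rm vir}$ is the moving part.

The second concerns unbalanced nodes. The smoothing parameter of such a node has nonzero weight, so the node persists in every fixed deformation. Cutting at an unbalanced node mapped to $F$ presents the fixed locus as a fibre product $\mathcal Y_1\times_F\mathcal Y_2$, and
$$[\mathcal Y]^{\rm loc}=\frac{\wedge(N_F^*)}{1-L'L''}\;\Delta_F^!\big([\mathcal Y_1]^{\rm loc}\boxtimes[\mathcal Y_2]^{\rm loc}\big).\tag{2}$$
Here $L',L''$ are the cotangent lines of the branches. This is the cutting formula [Lee, Qu], applied to the fixed and moving parts of the normalization sequence. It holds for several nodes at once, equivariantly for their permutations.

By virtual localization and (b), $J=J_X(t)$ is $\mathsf K\otimes\mathcal K$-valued, with Laurent polynomial part $1-q+t$. Moreover,
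$$\pi_\alpha J_F=\wedge(N_F^*)\sum_{\mathcal Y}Q^d\,\mathrm{ev}_{0*}\frac{[\mathcal Y]^{\rm loc}\,t^{[n]}}{1-qL_0}.\tag{3}$$
The sum is over fixed components on which $\mathrm{ev}_0$ maps to $F$ and $L_0$ has weight $\alpha$. We say these have *type* $(F,\alpha)$.

## 4. The vertex condition

**Proposition 2.** *$J=J_X(t)$ satisfies (V).*

*Proof.* Let $\mathcal T$ be the disjoint union of $F$ and all fixed components of types $(F,\alpha)$ with $\alpha\ne0$. It maps to $F$ by the identity and by $\mathrm{ev}_0$. Define a class $W$ on $\mathcal T$ by
$$W|_F=t_F(q),\qquad W|_{\mathcal Y}=Q^d\,\wedge(N_F^*)\frac{[\mathcal Y]^{\rm loc}\,t^{[n]}}{1-qL_0}.$$
By (3), its push-forward is $\tau=J_F-\pi_0J_F-(1-q)$. Up to any given order, $W$ has a common denominator as in (c).

Consider a fixed map of type $(F,0)$. Take the maximal connected subcurve through the marking $0$ on which the torus acts trivially. It is a stable map to $F$. Each of its other distinguished points is either a marking, or an unbalanced node carrying a map of type $(F,\alpha)$ with $\alpha\ne0$. Conversely, all such data glue to a fixed map. So the components of type $(F,0)$, over all $n$ and $d$, form the stack
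$$\coprod_{r,d_0}\big[\big(\overline M_{0,1+r}(F,d_0)\times_{F^r}\mathcal T^r\big)/S_r\big].$$

By (1) and (2), the class $Q^d[\mathcal Y]^{\rm loc}t^{[n]}$ on this stack equals
$$Q^{d_0}\,\Delta_{F^r}^!\left(\frac{\mathcal O^{\rm vir}}{\wedge((R\pi_*\mathrm{ev}^*N_F)^*)}\boxtimes W^{\boxtimes r}\right),$$
with $q$ in the $i$-th copy of $W$ replaced by $L_i$. Clear denominators and push forward along $\mathcal T^r\to F^r$. Push-forward commutes with $\Delta^!$ and with external powers, so $W^{\boxtimes r}$ becomes $\tau^{[r]}$. Now (3) gives $\pi_0J_F=\mathcal V_F(\tau)$. ∎

## 5. The gluing condition

**Proposition 3.** *$J=J_X(t)$ satisfies (G).*

*Proof.* Fix $\alpha$ and $k$. We construct a class on $X_\alpha$ with the required restrictions.

**Step 1: the target.** Write $k=\kappa/c$, with $\kappa$ an integral cocharacter and $c\ge2$. Let
$$E=\big[\big(X\times(\mathbb A^2\setminus0)\big)/\mathbb G_m\big],\qquad s\cdot(x,z,\zeta)=(\kappa(s)x,\;s^cz,\;s\zeta).$$
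This is a smooth Deligne–Mumford stack with projective coarse space. It is an $X$-bundle over the weighted line $\mathcal P=\mathbb P(c,1)$. The fibre over $0=\{z=0\}$ is $X$. The fibre over $\infty=\{\zeta=0\}=B\mu_c$ is $[X/\mu_c]$.

Let $\widehat T=T\times\mathbb G_m$ act by $(g,q)(x,z,\zeta)=(gx,q^{-1}z,\zeta)$. The cotangent line of $\mathcal P$ at $0$ then has character $q$. The one-parameter subgroup
$$\sigma(s)=(\kappa(s)^{-1},s^c)$$
acts by $(x,z,\zeta)\mapsto(x,z,s\zeta)$. In particular, it acts trivially on the fibre over $\infty$.

Sections of $[X/\mu_c]\to B\mu_c$ form the smooth projective variety $Y=X^{\kappa(\mu_c)}$. The element $(g,q)$ acts on $Y$ as $g\,\kappa(q^{1/c})$. Since $\langle b\alpha,\kappa\rangle=bc$, we have $X_\alpha\subset Y$, and $\widehat T$ acts on $X_\alpha$ through the character $u_\alpha$. Decomposing bundles under $\ker u_\alpha$ gives
$$K_{\widehat T}(X_\alpha)=K_{\mathbb G_m}(X_\alpha)\otimes_{\mathbb Q[u^{\pm1}]}R[q^{\pm1}],\qquad u\mapsto u_\alpha.\tag{4}$$

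A $T$-equivariant line bundle on $X$ induces a line bundle on $E$. So a curve in $E$ has a class $\beta\in\operatorname{Hom}(\operatorname{Pic}^TX,\mathbb Q)$. A line of weight $v$ at a fixed point induces $\mathcal O(\langle v,\kappa\rangle)$ on the constant section through that point. This bundle has degree $\langle v,k\rangle$. Hence constant sections through $F$ have class $\mu_F^\alpha$.

**Step 2: a proper moduli space.** Let $\mathcal N$ be the stack of genus-zero twisted stable maps to $E$ of class $\beta$ and degree one over $\mathcal P$. We take one marking with isotropy $\mu_c$ and $n$ unordered ordinary markings. This stack is proper and has an equivariant perfect obstruction theory [AV, AGV].

Let $U\subset\mathcal N$ be the open substack where no component maps into the fibre over $\infty$. For a map in $U$, the preimage of $\infty$ is a single smooth point of the horizontal component. Degree one forces its isotropy order to be divisible by $c$, so it is the twisted marking. Thus the curve maps isomorphically to $\mathcal P$ near $\infty$. Restriction to $\infty$ defines an equivariant morphism $\mathrm{ev}_\infty:U\to Y$.

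We claim that $Z_{n,\beta}=U\cap\mathcal N^\sigma$ is proper. A $\sigma$-fixed map outside $U$ has a node over $\infty$ joining the horizontal component to a vertical one. The group $\sigma$ acts nontrivially on the first. By stability it acts trivially on the second, since it acts trivially on that fibre. So the node is unbalanced, and it persists in $\sigma$-fixed deformations. It stays over $\infty$ because its image in $\mathcal P$ is fixed. Hence $\mathcal N^\sigma\setminus U$ is open in $\mathcal N^\sigma$, which proves the claim.

**Step 3: the class.** On $Z_{n,\beta}$ the ordinary markings are $\sigma$-fixed and distinct from the twisted marking. They therefore map to the fibre $X$ over $0$, and $t^{[n]}$ is defined. Using fixed and moving parts for $\sigma$, and keeping the $\widehat T$-action, put
$$\xi=(1-q)\sum_{n,\beta}Q^\beta\,\mathrm{ev}_{\infty*}\big([Z_{n,\beta}]^{\rm loc}\,t^{[n]}\big).$$

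By (a), the only denominators needed are nonzero elements of $R$ and elements $1-q^re^v$ with $r\ne\langle v,k\rangle$. These are units of $\mathcal O_\alpha$. Indeed, if $r\neq0$, the zeros of $1-q^re^v$ have slope $v/r$, and $\langle v/r,k\rangle\ne1$. So the terms of $\xi$ have coefficients in $K_{\widehat T}(Y)\otimes_{R[q^{\pm1}]}\mathcal O_\alpha$. By restriction to $X_\alpha$ and (4), it now suffices to prove
$$\xi|_F=Q^{\mu^\alpha_F}\,\Gamma_F^\alpha\,J_F.\tag{5}$$

**Step 4: its restrictions.** Apply virtual localization for $\widehat T$ on $Z_{n,\beta}$. The two successive moving parts add up to the $\widehat T$-moving part of the obstruction theory of $\mathcal N$.

The horizontal component of a $\widehat T$-fixed map is a constant section through a point of some $F$. At $0$ it carries nothing, or one marking, or a $T$-fixed stable map to $X$ of class $\beta-\mu_F^\alpha$. Every nonempty $Z_{n,\beta}$ contains such a map, so each coefficient of $\xi$ is a finite sum.

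The bare sections form a copy of $F$. Their twisted marking cannot move, because $\mu_c$ acts nontrivially on the tangent line at $\infty$. So their virtual normal bundle $B_F$ is the Euler characteristic along $\mathcal P$ of the bundle induced by $N_F$.

Put $a_w=\langle w,k\rangle$. The summand $C_{F,w}^*$ induces $C_{F,w}^*\boxtimes\mathcal O(-ca_w)$. The cohomology of $\mathcal O(-ca_w)$ has a basis of monomials $z^i\zeta^j$ with $ci+j=-ca_w$. Those with $i,j\ge0$ span $H^0$, those with $i,j<0$ span $H^1$, and $z^i\zeta^j$ has character $q^i$. Dualizing, and using the action on $Y$ from Step 1, we get
$$B_F^*=\sum_wC_{F,w}\Big(\sum_{a_w\le r\le0}q^r-\sum_{0<r<a_w}q^r\Big),\qquad N_{F/Y}^*=\sum_{w:\,a_w\in\mathbb Z}q^{a_w}C_{F,w}.$$
Therefore $\wedge(N_{F/Y}^*)/\wedge(B_F^*)=\Gamma_F^\alpha$. The numerator is the factor produced by pushing forward from $F$ to $Y$ and restricting back.

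A special point at $0$ can move along the section, which contributes $1/(1-q)$. A node there also contributes the gluing factor $\wedge(N_F^*)/(1-qL_0)$, by (2) for the target $E$. In this use of (2), the extra normal direction $T_0\mathcal P$ cancels against the deformation of the vertical curve to nearby fibres.

After removing the common factor $Q^{\mu^\alpha_F}\Gamma^\alpha_F$, the three kinds of fixed maps thus contribute to $\xi|_F$ the terms
$$1-q,\qquad t_F(q),\qquad \wedge(N_F^*)\sum_{\mathcal Y}Q^d\,\mathrm{ev}_{0*}\frac{[\mathcal Y]^{\rm loc}\,t^{[n]}}{1-qL_0}.$$
Here $\mathcal Y$ runs over all fixed components with $\mathrm{ev}_0(\mathcal Y)\subset F$. By (3) the sum is $J_F$. This proves (5). ∎

## 6. Proof of Theorem A

We now show that (G) is a recursion. Fix $\alpha\ne0$ and put $h(F)=\mu_F^\alpha(\mathcal A)$. Write $F\prec F'$ if $F$ and $F'$ lie in the same component of $X_\alpha$ and $h(F)<h(F')$. Let $C_F^+$ be the part of the conormal bundle of $F$ in $X_\alpha$ with positive $\mathbb G_m$-weights.

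**Lemma 4.** *Restriction identifies $K_{\mathbb G_m}(X_\alpha)$ with the image of a $\mathbb Q[u^{\pm1}]$-linear endomorphism $\Theta$ of $\mathsf K[u^{\pm1}]$. Its diagonal entries are $\wedge(C_F^+)$, and its other entries $\Theta^{FF'}$ vanish unless $F\prec F'$. Its cokernel is killed by $(1-u^N)^N$ for some $N\geq1$.*

*Proof.* Work on one component of $X_\alpha$. After twisting by a character, $\mathcal A$ is $\mathbb G_m$-equivariant there, with weight $h(F)/b+\text{const}$ at $F$.

The cells $S_F=\{x:\lim_{s\to0}sx\in F\}$ are affine bundles over $F$, with conormal bundle $C_F^+$ along $F$ [BB]. In the embedding given by $\mathcal A$, the union of the cells with $h(F)\le h_0$ is cut out by the vanishing of weight coordinates. So this union is closed. The cells of height exactly $h_0$ are disjoint, and closed in the complement of the lower cells.

For $a$ in a basis of $K(F')$, pull $a$ back to $S_{F'}$, extend it to a coherent sheaf class on the closure, and push it forward to $X_\alpha$. These classes generate $K_{\mathbb G_m}(X_\alpha)$, by the localization sequence and homotopy invariance. Such a class restricts to $\wedge(C_{F'}^+)a$ on $F'$. It restricts to zero on any other $F$ with $h(F)\ge h(F')$. These restrictions define $\Theta$.

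Finally, $\wedge(C_F^+)$ is a product of factors $1-u^j$ plus a nilpotent element. So it divides some $(1-u^N)^N$. Triangularity then shows that $\Theta$ is injective, hence so is restriction, and gives the claim on the cokernel. ∎

**Lemma 5.** *For each $v\in\mathsf K\otimes\mathcal O_\alpha$ there is a unique $p=\mathcal E_\alpha(v)\in\mathsf K\otimes P_\alpha$ with $\Gamma^\alpha(v+p)\in\mathcal G_\alpha$. The map $\mathcal E_\alpha$ is $\mathbb F$-linear, and $\mathcal E_\alpha^{FF'}=0$ unless $F\prec F'$. It vanishes on $(1-u_\alpha^N)^N\,\mathsf K\otimes\mathcal O_\alpha$ for some $N\geq1$.*

*Proof.* The class $\wedge(q^rC_{F,w})$ is a power of $1-q^re^w$ plus a nilpotent element. So it is a unit of $K(F)\otimes\mathcal O_\alpha$ unless $w=r\alpha$. In that case $r=\langle w,k\rangle$. Such a factor never occurs in the denominator of $\Gamma_F^\alpha$, and it occurs in the numerator exactly when $r>0$. Hence
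$$\Gamma^\alpha_F=\gamma_F\cdot\wedge(C_F^+)\big|_{u=u_\alpha},$$
where $\gamma_F$ is a unit.

Put $B=(\Gamma^\alpha)^{-1}\Theta\gamma$, with $u=u_\alpha$. By Lemma 4, $B$ is unitriangular for $\prec$. Moreover, $\Gamma^\alpha g\in\mathcal G_\alpha$ if and only if $\pi_\alpha B^{-1}g=0$.

The operator $\nu=\pi_\alpha\circ(1-B^{-1})$ is strictly triangular, hence nilpotent. For $g=v+p$, the condition reads $p=\nu(v+p)$. Its unique solution is given by the finite sum
$$\mathcal E_\alpha=\nu+\nu^2+\cdots .$$
The last assertion follows from the last assertion of Lemma 4, because $\Gamma^\alpha$ has no pole of slope $\alpha$. ∎

Suppose $F\prec F'$. The weights of an equivariant line bundle at $F$ and $F'$ agree on $\ker e^{b\alpha}$, so they differ by an integer multiple of $b\alpha$. Therefore
$$d_\alpha^{FF'}=\mu_{F'}^\alpha-\mu_F^\alpha$$
lies in $\operatorname{Hom}(\operatorname{Pic}X,\mathbb Z)$, and $|d_\alpha^{FF'}|>0$. Also $|d_\alpha^{FF'}|\,\alpha$ is the difference of the weights of $\mathcal A$ at $F'$ and $F$. So only finitely many triples $(\alpha,F,F')$ have a given value of $|d_\alpha^{FF'}|$.

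Let $\widehat{\mathcal E}_\alpha$ be the matrix with entries $Q^{d_\alpha^{FF'}}\mathcal E_\alpha^{FF'}$. Applying Lemma 5 to each coefficient shows that (G) is equivalent to
$$\pi_\alpha f=\widehat{\mathcal E}_\alpha(f-\pi_\alpha f)\qquad\text{for all }\alpha\ne0.\tag{6}$$

*Proof of Theorem A.* Necessity is Propositions 2 and 3.

A series $f$ as in the theorem has Laurent polynomial part $1-q+t$ and satisfies (V) and (G) exactly when it is a fixed point of
$$\Phi_t(f)=1-q+t+\mathcal V\big(f-\pi_0f-(1-q)\big)+\sum_{\alpha\ne0}\widehat{\mathcal E}_\alpha(f-\pi_\alpha f).\tag{7}$$
Here $\mathcal V=(\mathcal V_F)_F$.

The map $\Phi_t$ strictly raises the order of a difference of two such series. For the last term, this holds because $|d_\alpha^{FF'}|>0$. For $\mathcal V$, it follows from (1), because each term has $d\ne0$ or at least two small insertions.

So $\Phi_t$ has exactly one fixed point, namely $\lim_m\Phi_t^m(1-q)$. By Propositions 2 and 3, that fixed point is $J_X(t)$. ∎

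## 7. Proof of Theorem B

We must show that $I_\alpha=\mathcal E_\alpha$.

Each component of a chain in $\mathcal C_\alpha^{FF'}$ has cotangent weights $\alpha$ and $-\alpha$ at its two ends. The weight of an equivariant line bundle changes along such a component by its degree times $\alpha$. So the chain has degree $d_\alpha^{FF'}=\mu_{F'}^\alpha-\mu_F^\alpha$, and $L_1$ has weight $-\alpha$. By (b), $I_\alpha$ is well defined, and it vanishes on multiples of $(1-u_\alpha^N)^N$ for sufficiently divisible $N$.

In a fixed map of type $(F,\alpha)$, take the maximal balanced chain starting at the marking $0$. Its far end lies in some $F'$, and there are three possibilities.

* The end is an unmarked smooth point. Compared with $\mathcal C_\alpha^{FF'}$, one normal direction is missing. This gives the factor $1-L_1$.
* The end is a marking. This gives $t_{F'}(L_1)$.
* The end is an unbalanced node, carrying a map of type $(F',\alpha')$ with $\alpha'\ne\alpha$. By (2) and (3), these maps give $(\pi_{\alpha'}J_{F'})(L_1)$.

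Summing, we find
$$\pi_\alpha J_F=\sum_{F'}Q^{d_\alpha^{FF'}}I_\alpha^{FF'}(J_{F'}-\pi_\alpha J_{F'}).$$
Put $D=I_\alpha-\mathcal E_\alpha$ and subtract (6). For every input $t$ and every $F$,
$$\sum_{F'}Q^{d_\alpha^{FF'}}D^{FF'}(J_{F'}-\pi_\alpha J_{F'})=0.\tag{8}$$

Suppose $D\ne0$. Choose a nonzero entry $D^{FF'}$ with $|d_\alpha^{FF'}|$ minimal. It factors through reduction modulo some $(1-u_\alpha^N)^N$, and Laurent polynomials surject onto that quotient of $\mathcal O_\alpha$. So $D^{FF'}(v)\ne0$ for some $v\in K(F')\otimes\mathbb F[q^{\pm1}]$.

Take $A=\mathbb Q[\varepsilon]$, with $\Psi^r\varepsilon=0$ for $r>1$, and $t=\varepsilon v$. The coefficient of $\varepsilon$ in $J-\pi_\alpha J$ is $v$ plus terms with $|d|>0$. By minimality, the coefficient of $\varepsilon Q^{d_\alpha^{FF'}}$ in (8) is $D^{FF'}(v)$. This is a contradiction. ∎

## 8. Cohomology and rigidity

### Theorems A and B in cohomology

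Use rational equivariant cohomology, with $R=\operatorname{Sym}\mathsf M_{\mathbb Q}$ and with $H^2$ in place of $\operatorname{Pic}$. From now on $z$ denotes the weight of the character $q$. Make the following replacements.

| K-theory | Cohomology |
|---|---|
| $\wedge(V)$ | the Euler class $e(V^*)$ |
| $1-q$ and $1-qL$ | $-z$ and $-z-\psi$ |
| $\mathbb F[q^{\pm1}]$ | $\mathbb F[z]$ |
| points of slope $\alpha$ | the point $z=-\alpha$ |
| $u\mapsto u_\alpha$ | $c_1(u)\mapsto b(z+\alpha)$ |
| $(1-u_\alpha^N)^N$ | $(z+\alpha)^N$ |
| $t^{[n]}$ | the ordinary product $\prod_i\mathrm{ev}_i^*t(\psi_i)$ |

There are no Adams operations. If there is odd cohomology, take $A$ supercommutative and $t$ even.

Only two ingredients of the proofs change. First, Lemma 1 is replaced by the following fact: on a proper stack, an equivariant class that vanishes on every orbit is nilpotent. To see it, cover the stack by finitely many neighbourhoods of orbits of the compact torus on which the class vanishes. As in (a), Euler classes of moving bundles then become invertible after inverting linear forms that are nonzero on $S'$.

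Second, in Lemma 4 we use the Gysin sequences of the Białynicki-Birula filtration. They break into short exact sequences, because the Euler classes of the normal bundles of the cells are not zero divisors. Extending the Gysin images of classes on the cells gives the triangular generators.

Virtual localization and (2) hold in cohomology [GP]. With these substitutions, §§4–7 prove the cohomological Theorems A and B.

### Recovering $\mathcal G_\alpha$ from $K_T(X)$

**Lemma 6.** *The subalgebra $K_T(X)\subset\mathsf K\otimes R$ determines $K_{\mathbb G_m}(X_\alpha)\subset\mathsf K[u^{\pm1}]$ for every $\alpha\neq0$.*

*Proof.* Write $b\alpha=a\chi$ with $\chi$ primitive and $a\ge1$. Embed $\mathbb Q[u^{\pm1}]$ in $R$ by $u=e^{a\chi}$. Let $\phi_j$ be the $j$-th cyclotomic polynomial, and let $\mathfrak p_j\subset R$ be the prime generated by $\phi_{aj}(e^\chi)$. We claim that for $\xi\in\mathsf K[u^{\pm1}]$,
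$$\xi\in K_{\mathbb G_m}(X_\alpha)\iff \xi\in K_T(X)_{\mathfrak p_j}\ \text{ for all }j\ge1 .$$

By the last assertion of Lemma 4, the left side can be tested at the primes $(\phi_j(u))$. The ring $R_{\mathfrak p_j}$ is faithfully flat over $\mathbb Q[u^{\pm1}]_{(\phi_j)}$. Also $K_{\mathbb G_m}(X_\alpha)\otimes_{\mathbb Q[u^{\pm1}]}R=K_T(X_\alpha)$. So the left side is equivalent to $\xi\in K_T(X_\alpha)_{\mathfrak p_j}$ for all $j$.

For a prime $\mathfrak p\subset R$, let $H$ be the common kernel of the characters $e^w$ with $1-e^w\in\mathfrak p$. Thomason's concentration theorem [Th] says that restriction from a smooth $T$-variety to its $H$-fixed locus is an isomorphism on $K_T(\,\cdot\,)_{\mathfrak p}$. For $\mathfrak p_j$ we have $H=\ker e^{aj\chi}$, so $X^H=(X_\alpha)^H$. Hence $K_T(X)_{\mathfrak p_j}=K_T(X_\alpha)_{\mathfrak p_j}$. ∎

### Proof of Theorem C

**Part 1.** If an equivariant line bundle is trivial on $X^T$, its class in $K_T(X)$ is $1$. Taking determinants shows that it is torsion. So $\operatorname{Pic}^T(X)_{\mathbb Q}$ embeds in $\operatorname{Pic}^T(X^T)_{\mathbb Q}$, with image $\det K_T(X)$. This identifies the rational degree spaces of $X$ and $X'$, compatibly with the $\mu_F^\alpha$ and with degrees of curves in the fixed loci.

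The maps $\mathcal V_F$ and $\Gamma^\alpha$ agree for $X$ and $X'$ by hypothesis. The modules $\mathcal G_\alpha$ agree by Lemma 6. So the operators $\widehat{\mathcal E}_\alpha$ agree, by the uniqueness in Lemma 5.

Formula (7) does not involve $\mathcal A$. Hence the iterates $\Phi_t^m(1-q)$ agree coefficient by coefficient. Each coefficient is eventually constant in $m$, so the limits agree.

**Part 2.** Degrees are identified through $H_T^2$. Cut a fixed stable map of any genus at all its unbalanced nodes. A piece with trivial torus action is a stable map to some $F$. Any other piece is a balanced chain. It cannot be a cycle, because $h$ increases strictly along it.

Virtual localization and (2), which holds equally for nonseparating nodes, therefore write each invariant as a sum over decorated graphs, as in [MM, §2]. Expand the node factors in the nilpotent parts of the $\psi$-classes, and apply the Künneth formula to the diagonals. Each term becomes a universal expression in three kinds of quantities:

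* classical integrals on the $F$;
* $N_F$-twisted descendant invariants of the $F$;
* the numbers $\int_{[\mathcal C_\alpha^{FF'}]^{\rm loc}}\mathrm{ev}_0^*(a)\,\psi_0^i\;\mathrm{ev}_1^*(a')\,\psi_1^j$.

An unmarked end of a chain merely inserts a factor $-\psi$. The first two kinds agree for $X$ and $X'$ by hypothesis. Up to sign, the third are the coefficients at $z=\infty$ of $\int_Fa\,I_\alpha^{FF'}(a'z^j)/e(N_F)$. They agree by the cohomological Theorem B.

**Part 3.** After tensoring with $\mathbb F$, the isomorphism is one between finite products of copies of $\mathbb F$. So it is induced by a bijection of fixed points. This bijection preserves the tangent representations, and part 1 applies.

By Lemma 6, the bijection also identifies the groups $K_{\mathbb G_m}(X_\alpha)$. The equivariant cohomology of $X$, or of $X_\alpha$, is generated over that of a point by the classes of cell closures. These are the leading terms of the Chern characters of their structure sheaves. So it is generated by homogeneous components of Chern characters, and these can be computed at the fixed points. Thus part 2 applies. ∎

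## 9. Examples

**Givental's theorem.** Let $X$ be GKM. Each component of $X_\alpha$ is a point or an invariant curve $C\cong\mathbb P^1$. In the second case $C$ joins fixed points $x,y$, with cotangent weight $w=m\alpha$ at $x$ for an integer $m>0$. The corresponding summand of $\mathcal G_\alpha$ consists of the pairs in $\mathcal O_\alpha^2$ that are congruent modulo $1-q^me^w$.

So (G) says that the poles of $f_x$ of nonzero slope are simple, lie at roots $q_0$ of such polynomials, and satisfy
$$\operatorname{Res}_{q_0}f_x\frac{dq}q=Q^{m[C]}\,f_y(q_0)\,\operatorname{Res}_{q_0}\frac{\Gamma^\alpha_y}{\Gamma^\alpha_x}\frac{dq}q .$$
By Theorem B, the last factor is the recursion coefficient given by the $m$-fold cover of $C$. For $X=\mathbb P^N$, Theorem A is therefore the theorem of [G2].

**A family of orbits.** We work in cohomology. Let $\mathbb G_m$ act on $\mathbb P^2$ with cotangent weights $(\lambda,2\lambda)$, $(-\lambda,\lambda)$, $(-2\lambda,-\lambda)$ at the fixed points $0,1,2$. Take $\alpha=\lambda$ and put $y=z+\lambda$. Then
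$$\Gamma_0=-2y^2(y+\lambda),\qquad\Gamma_1=-\frac y\lambda,\qquad\Gamma_2=\frac1{2\lambda^2(y+\lambda)} .$$
The module $\mathcal G_\alpha$ consists of the regular triples with $y\mid\xi_1-\xi_2$ and $y^2\mid\xi_0-2\xi_1+\xi_2$. Theorem B gives
$$I^{01}(v)=\frac{v(-\lambda)}{\lambda^2y},\qquad I^{12}(v)=-\frac{v(-\lambda)}{2\lambda^2y},\qquad I^{02}(v)=-\frac{v(-\lambda)}{4\lambda^4y^2}+\frac{v'(-\lambda)}{4\lambda^4y}.$$
The last is the edge integral over the pencil of invariant conics.

For $t=0$, recursion (6) gives the principal part $-(1+2y/\lambda)/(4\lambda^3y^2)$ for the $Q^2$-coefficient of $J_0$ at $y=0$. This agrees with the known hypergeometric coefficient $-1/\big(4z(z+\lambda)^2(2z+\lambda)(z+2\lambda)\big)$.
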